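# Holomorphic affine connections force an infinite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Dumitrescu and McKay that a compact complex manifold with a holomorphic affine connection has infinite fundamental group. In fact the fundamental group has an infinite linear quotient, and a connection transverse to a foliation suffices. We also disprove two neighbouring conjectures in every dimension at least five. There are simply connected compact complex manifolds with trivial canonical bundle that carry rigid holomorphic geometric structures of affine type. There are also holomorphic Riemannian metrics on compact manifolds that are not locally homogeneous on any open set.

## 1. Introduction

All manifolds are connected and of positive dimension. A compact Kähler manifold with a holomorphic affine connection is finitely covered by a torus [IKO]. There are many non-Kähler examples, such as Hopf manifolds, Inoue surfaces and compact quotients of complex Lie groups. Dumitrescu and McKay [DM] conjectured that none has finite fundamental group. Besides the Kähler and Moishezon cases, this was known:

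- in algebraic dimension zero [DM] (see also [BDM]);
- for Levi-Civita connections of holomorphic Riemannian metrics [BD1];
- when $K_M$ is trivial and $M$ is a Fujiki manifold, a threefold, or of algebraic dimension at most one [BCDG];
- when $K_M$ is trivial and either $TM$ is semistable for a Gauduchon metric or $h^0(TM)=h^0(T^*M)$ [BD3].

We prove the conjecture in general. A *transverse connection* on $M$ is a nonsingular holomorphic foliation of codimension $q\ge1$, together with holomorphic affine connections on its local leaf spaces that agree under the transition maps. An affine connection on $M$ is the case where the leaves are points.

**Theorem A.** *If a compact complex manifold $M$ has a transverse connection, then $\pi_1(M)$ has a finite-dimensional complex representation with infinite image. In particular, a compact complex manifold with finite fundamental group has no holomorphic affine connection.*

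A holomorphic projective connection and a holomorphic connection on $K_M$ together determine a holomorphic affine connection. So we obtain the following statement, conjectured in [BD2] for trivial $K_M$.

**Corollary.** *A compact complex manifold with vanishing first Bott–Chern class and a holomorphic projective connection has infinite fundamental group.*

The results quoted from [BCDG, BD3] hold for all rigid holomorphic geometric structures of affine type. They were evidence for the conjecture that such a structure forces $\pi_1(M)$ to be infinite when $K_M$ is trivial ([BD1, Conjecture 1.2], [BCDG], [BD3]). That conjecture is false.

**Theorem B.** *For every $n\ge5$ there is a simply connected compact complex $n$-fold with trivial canonical bundle that carries a rigid holomorphic geometric structure of affine type.*

Holomorphic Riemannian metrics on compact threefolds are locally homogeneous [Du2], and this was conjectured in all dimensions [BD1, Conjecture 1.1]. That is also false.

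**Theorem C.** *For every $n\ge5$ there is a compact complex $n$-fold with a holomorphic Riemannian metric that is not locally homogeneous on any nonempty open set.*

We do not decide dimension four in Theorems B and C, or the broader conjecture of [DM] on general Cartan geometries.

**Outline of the proof of Theorem A.** Allowing foliations lets us choose a counterexample of minimal codimension. Minimality implies that covariant tensors detect every normal vector (§3). It follows that the space of orbits of the Killing fields is birationally an orbifold of general type (§4). A second use of minimality shows that the Killing fields have no zeros (§5), so the orbit space is a compact orbifold. On it the connection forces equality in the Bogomolov inequality for a stable Higgs bundle, which gives the representation (§6). Sections 7 and 8 are independent of this proof.

## 2. Orbifolds of general type

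Orbifolds are effective and may have isotropy along divisors. Bundles on them are orbibundles.

Let $Y$ be a normal projective variety and let $\Delta=\sum(1-1/m_D)D$, with integers $m_D\ge1$. A rational tensor on $Y$ is an *orbifold tensor* if, at a general point of each prime divisor $D=\{y_1=0\}$, it becomes holomorphic after the substitution $y_1=u^{m_D}$. These substitutions are orbifold charts outside a subset of codimension two.

We use the following three theorems.

**(CP)** *If $Y$ is smooth, $\Delta$ has simple normal crossings, and a big line bundle maps nontrivially to a tensor power of the orbifold cotangent bundle, then $K_Y+\Delta$ is big* ([CP, §7]; see also [Cl]).

**(BCHM)** *For such a smooth pair with $K_Y+\Delta$ big, there is a birational contraction to a projective klt pair $(Z,\Delta_Z)$, where $\Delta_Z$ is the image of $\Delta$ and $K_Z+\Delta_Z$ is ample. On a common resolution, the pullback of $K_Y+\Delta$ is the pullback of $K_Z+\Delta_Z$ plus an effective divisor exceptional over $Z$* [BCHM].

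**(S)** *A stable Higgs bundle $H$ on a compact Kähler orbifold $(B,\omega)$ of dimension $b$ has a Hermitian–Einstein metric. If $b=1$ or $(c_1^2-2\operatorname{rk}(H)\operatorname{ch}_2)(H)\cdot\omega^{b-2}=0$, the associated Hitchin–Simpson connection is projectively flat.* This is [Si, Theorem 1 and Proposition 3.4]. For existence of the metric on orbifolds, see [ZZZ, §3].

We also need a consequence of polystability. Its proof follows Enoki [En] and Guenancia [Gu]; semistability for pairs is in [GT].

**Lemma 2.1.** *Let $(Z,\Delta_Z)$ be a projective klt pair as above, of dimension $b\ge1$, with $L=K_Z+\Delta_Z$ ample. Its orbifold tangent sheaf is $L$-semistable of negative slope. The algebra of its endomorphisms is a product of copies of $\mathbb C$.*

*Proof.* Take a log resolution and give its exceptional divisors large multiplicities. Since the pair is klt, we obtain a compact Kähler orbifold $p:\mathcal Z\to Z$ with $K_{\mathcal Z}=p^*L+F$, where $F\ge0$ is exceptional. We suppress factors of $2\pi$.

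Let $\chi\ge0$ be a smooth form in $c_1(p^*L)$. Kodaira's lemma gives a Kähler form $\omega_0$, a divisor $\Sigma\supset\operatorname{Supp}F$, and a function $\psi\le0$ with logarithmic poles along $\Sigma$, such that $\chi+dd^c\psi\ge\omega_0$ off $\Sigma$. Let $s$ define a multiple $kF$. Fix a smooth metric on $F$ with curvature $\Theta$, and a volume form $\Omega$ with $-\operatorname{Ric}\Omega=\chi+\Theta$. For $t,\varepsilon\in(0,1]$, the orbifold Aubin–Yau theorem solves
$$\omega^b=e^u(|s|^2+\varepsilon)^{1/k}\Omega,\qquad \omega=\chi+t\omega_0+dd^cu>0 .$$
Then $\operatorname{Ric}\omega+\omega=t\omega_0-\Theta_\varepsilon$, where
$$\Theta_\varepsilon=\Theta+\tfrac1k dd^c\log(|s|^2+\varepsilon)\ge-C\rho_\varepsilon\omega_0,\qquad \rho_\varepsilon=\frac{\varepsilon}{|s|^2+\varepsilon}.$$

The usual estimates hold uniformly in $t$ and $\varepsilon$. Since $\int e^u|s|^{2/k}\Omega\le C$, Jensen's inequality and compactness of quasi-plurisubharmonic functions give $u\le C$. At a minimum of $u-\psi$ we have $\omega\ge\omega_0$, so $u\ge\psi-C$. Since $dd^c\log(\omega^b/\omega_0^b)\ge-C\omega_0$, the Aubin–Yau inequality gives
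$$\Delta_\omega\log\operatorname{tr}_{\omega_0}\omega\ge-C\operatorname{tr}_\omega\omega_0,\qquad\text{while}\qquad \Delta_\omega(u-\psi)\le b-\operatorname{tr}_\omega\omega_0 .$$
The maximum principle for $\log\operatorname{tr}_{\omega_0}\omega-(C+1)(u-\psi)$ then gives $\omega\le Ce^{-C\psi}\omega_0$. For fixed $t$, the same argument with $\psi=0$ gives $\omega\le C_t\omega_0$.

The lower bound on $\Theta_\varepsilon$ implies
$$\delta:=\int|\operatorname{Ric}\omega+\omega|\,\omega^b\le C\Big(t+F\cdot[\omega]^{b-1}+\int\rho_\varepsilon\,\omega_0\wedge\omega^{b-1}\Big).$$
The middle term is $O(t)$ because $F$ is exceptional. For fixed $t$, the last term tends to zero with $\varepsilon$. We can therefore let $t,\varepsilon\to0$ so that $\delta\to0$. By Evans–Krylov, a subsequence converges smoothly off $\Sigma$ to a Kähler metric $\omega_\infty$ with $\operatorname{Ric}\omega_\infty=-\omega_\infty$.

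By the Chern–Weil formula, every subsheaf of $T\mathcal Z$ has $\omega$-slope at most $-[\omega]^b/b+C\delta$. In the limit this gives semistability, with slope $-L^b/b$.

Let $\phi$ be an orbifold endomorphism. On $\mathcal Z$ its poles are bounded by an exceptional divisor $F'$. Away from $F'$, Bochner's formula gives
$$\Delta_\omega\log(1+|\phi|^2)\ge\frac{|\nabla\phi|^2}{(1+|\phi|^2)^2}-C|\operatorname{Ric}\omega+\omega| .$$
Integrating and using Poincaré–Lelong, we get
$$\int\frac{|\nabla\phi|^2}{(1+|\phi|^2)^2}\,\omega^b\le C\delta+C\,F'\cdot[\omega]^{b-1}\longrightarrow0 .$$
So $\phi$ is parallel for $\omega_\infty$.

The parallel endomorphisms form a finite-dimensional algebra closed under adjoints. The Kähler curvature $R(v,\bar w)v'$ is symmetric in $v,v'$, and $R(v,\bar w)$ commutes with parallel endomorphisms. Computing $R(\phi v,\bar w)\phi'v'$ in two ways gives $[\phi,\phi']R=0$. Contraction gives $[\phi,\phi']\operatorname{Ric}=0$, so $[\phi,\phi']=0$. This algebra is thus a product of copies of $\mathbb C$, and so is every unital subalgebra. ∎

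## 3. A minimal counterexample

In §§3–6 we suppose that $M$ has a transverse connection and that

**(H)** every finite-dimensional complex representation of $\pi_1(M)$ has finite image.

By inducing representations, (H) passes to finite étale covers. It implies that closed holomorphic $1$-forms vanish.

Among all transverse connections on all finite étale covers of $M$, choose one whose codimension $q\ge1$ is minimal, and call that cover $M$. Let $\mathcal F$ be the foliation and $N=TM/\mathcal F$. After symmetrizing, the connection is torsion-free. It gives a connection $\nabla$ on $N$, with curvature $R$.

A *basic tensor* is a global holomorphic section of some $N^{\otimes i}\otimes N^{*\otimes j}$ that is locally pulled back from the leaf spaces. It is *covariant* if $i=0$. The curvature is basic, and so is the covariant derivative of a basic tensor.

We will use the standard fact that a coherent sheaf with a holomorphic connection is locally free. In particular, a coherent subsheaf of a vector bundle that is preserved by a holomorphic connection is a subbundle.

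**Lemma 3.1.** *If a coherent subsheaf $P\subsetneq N$ is preserved by $\nabla$ and $R(P,N)N\subset P$, then $P=0$.*

*Proof.* The sheaf $P$ is a parallel subbundle, so it descends to the local leaf spaces. There it is integrable, because $\nabla$ is torsion-free. Let $v$ be a section of $P$, and let $u,w$ be vector fields that are projectable along $P$. Then $\nabla_vw=[v,w]+\nabla_wv\in P$, and
$$\nabla_v\nabla_uw=\nabla_u\nabla_vw+\nabla_{[v,u]}w+R(v,u)w\in P .$$
So $\nabla_uw$ is projectable, and $\nabla$ induces a transverse connection with normal bundle $N/P$. Minimality gives $P=0$. ∎

**Lemma 3.2.** *For every $x\in M$ and $0\ne v\in N_x$, some basic covariant tensor $s$ of positive degree satisfies $s(v,\cdot,\dots,\cdot)\ne0$.*

*Proof.* Let $U\subset N^*$ be generated by the local forms $s(\cdot,v_2,\dots,v_m)$, where $s$ ranges over the basic covariant tensors of positive degree. It is coherent, since increasing sequences of coherent subsheaves are locally stationary. It is preserved by $\nabla$, since $\nabla s$ and its permutations are again basic and covariant. So $U$ is a subbundle.

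We have $U\neq0$. If the $2$-form $\operatorname{tr}R$ is nonzero, this is clear. Otherwise $\det N$ is flat. By (H), some positive power of $\det N^*$ then has a nonzero parallel section, and this is a basic covariant tensor.

Let $P\subsetneq N$ be the annihilator of $U$. For each $s$, the expression $s(R(v,w)u,\dots)$ is a basic covariant tensor, so it vanishes for $v\in P$. Thus $R(P,N)N\subset P$, and $P=0$ by Lemma 3.1. ∎

By compactness, finitely many such tensors embed $N$ in a direct sum of tensor powers of $N^*$. Hence:

$(*)$ *Every tensor bundle of $N$ has a basic embedding in a direct sum of tensor powers of $N^*$.*

Let $\mathfrak a$ be the sheaf of vector fields on the local leaf spaces that preserve $\nabla$ and every basic tensor. We view them as local sections of $N$. They satisfy
$$\nabla_w(\nabla X)=R(w,X),\qquad \nabla_X\tau=(\nabla X)\cdot\tau\quad\text{for all basic }\tau, \tag{1}$$
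where endomorphisms act on tensors as derivations. The next lemma is a form of Nomizu's theorem [No].

**Lemma 3.3.** *The sheaf $\mathfrak a$ is a local system. At every $x$, the map $X\mapsto(X(x),\nabla X(x))$ identifies its stalk with*
$$\{(v,A)\in N_x\oplus\operatorname{End}N_x:\ \nabla_v\tau=A\cdot\tau\ \text{ for all basic }\tau\}.$$

*Proof.* On $N\oplus\operatorname{End}N$ consider the connection
$$D_w(v,A)=(\nabla_wv-Aw,\ \nabla_wA-R(w,v)).$$
Its parallel sections are the pairs $(X,\nabla X)$ with $X$ preserving $\nabla$. Put $\ell_\tau(v,A)=\nabla_v\tau-A\cdot\tau$. By the Ricci identity, the covariant derivative of $\ell_\tau$ is $\ell_{\nabla\tau}$. So the common kernel of all the $\ell_\tau$ is a $D$-parallel subbundle. By the Bianchi identities, the curvature of $D$ is $(0,\pm\ell_R)$. Hence $D$ is flat on this subbundle. ∎

Passing to a finite cover can only decrease the rank of $\mathfrak a$. Choose a cover on which the rank is minimal, and then, using (H), a further cover on which $\mathfrak a$ is constant. Call this cover $M$. From now on $\mathfrak a$ is a finite-dimensional space of basic sections of $N$. Its elements preserve all basic tensors, including each other, so $\mathfrak a$ is abelian. This device is adapted from [DM].

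Let $V\subset N$ be the saturation of the subsheaf generated by $\mathfrak a$. Its preimage $\mathcal G\subset TM$ is a possibly singular foliation. Let $b$ be its codimension, and let $M^\circ$ be the set where $V$ is a subbundle. The complement of $M^\circ$ has codimension at least two.

An *invariant tensor* is a holomorphic tensor of $N/V$ on $M^\circ$ that is basic for $\mathcal G$. Equivalently, it is basic for $\mathcal F$ and preserved by $\mathfrak a$. Invariant covariant tensors extend to holomorphic covariant tensors on $M$ by Hartogs' theorem.

**Lemma 3.4.** *We have $b\ge1$. There are meromorphic functions $f_1,\dots,f_b$ on $M$ with $\mathcal G=\bigcap\ker df_i$ generically, and a nonzero invariant covariant tensor $s_0$ such that every $f_is_0$ is holomorphic.*

*Proof.* Suppose $b=0$, so that $\mathfrak a$ spans $N$ generically. If $X\in\mathfrak a$ vanishes somewhere, all the constant functions $s(X,X_2,\dots,X_m)$, with $s$ basic covariant and $X_i\in\mathfrak a$, are zero. Then $X=0$ by Lemma 3.2. So a basis of $\mathfrak a$ is a frame of $N$. As $\mathfrak a$ is abelian, the dual $1$-forms are closed, which contradicts (H).

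The construction of the $f_i$ follows Gromov and [Du1]. Choose finitely many basic tensors whose equations cut out the subbundle in Lemma 3.3. They define a $GL_q$-equivariant holomorphic map $\Phi$ from the frame bundle of $N$ to a representation of $GL_q$. The Zariski closure $W$ of its image is irreducible. By Lemma 3.3, a vector $v\in N_x$ is the value of an element of $\mathfrak a$ exactly when $d\Phi$ sends its lifts to vectors tangent to the $GL_q$-orbit.

By Rosenlicht's theorem [Ro], the tangent spaces of the general orbits in $W$ are cut out by the differentials of invariant rational functions. Composing these with $\Phi$ gives meromorphic functions on $M$, from which we select $f_1,\dots,f_b$.

Let $h$ be an invariant rational function on $W$. The ideal $\{a\in\mathbb C[W]:ha\in\mathbb C[W]\}$ is nonzero and $GL_q$-stable, so it contains a nonzero finite-dimensional submodule $I$. The maps $a\mapsto a$ and $a\mapsto ha$ define equivariant regular maps $s,s':W\to I^*$ with $s\ne0$ and $s'=hs$. The module $I^*$ embeds in a sum of tensor representations. By $(*)$, there is therefore a nonzero basic covariant tensor $s_i$ such that $f_is_i$ is holomorphic.

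Insert elements of $\mathfrak a$ into as many arguments of $s_i$ as possible while keeping the result nonzero. The resulting tensor vanishes on $V$ in every remaining argument, so it is invariant. Its product with $f_i$ is still holomorphic. Let $s_0$ be the tensor product of these $b$ tensors. ∎

## 4. The orbit space is of general type

We use Campana's orbifold base [Ca]. The meromorphic first integrals of $\mathcal G$ form a finitely generated field of transcendence degree $b$. Let $Y$ be a smooth projective model of it, and let $f:M\dashrightarrow Y$ be the induced map. Every invariant tensor comes from a rational tensor on $Y$, because its coefficients with respect to $df_1,\dots,df_b$ are meromorphic first integrals.

By flattening [Hi], we may choose $Y$ so that $f$ becomes a flat morphism $\widehat M\to Y$ on a modification $\widehat M$ of $M$. Then every prime divisor of $M$ dominates either $Y$ or a divisor of $Y$. This remains true after further blow-ups of $Y$. Let $\widetilde M$ be a resolution of $\widehat M$.

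Consider a prime divisor of $M$ or $\widetilde M$ that dominates a prime divisor $D\subset Y$. At its general point, $f$ has the local form
$$(u_1,\dots,u_n)\longmapsto(u_1^m,u_2,\dots,u_b), \tag{2}$$
where $m$ is its multiplicity. Call $D$ *visible* if some divisor of $M$ dominates it. In that case let $m_D$ be the least multiplicity of such a divisor. Otherwise let $m_D$ be the multiplicity of any divisor of $\widetilde M$ dominating $D$.

All but finitely many $D$ are visible with $m_D=1$. Blowing up over the remaining ones, we may assume that $\Delta=\sum(1-1/m_D)D$ has simple normal crossings.

Holomorphic covariant tensors on $M$ pull back holomorphically to $\widetilde M$. So (2) shows:

$(**)$ *Every invariant covariant tensor is an orbifold tensor on $(Y,\Delta)$.*

Let $P$ be the least effective divisor on $Y$ with $\operatorname{div}f_i+P\ge0$ for all $i$. It is big, since the $f_i$ are algebraically independent. In codimension one, $\mathcal O(P)$ is generated by $1,f_1,\dots,f_b$. By Lemma 3.4 and $(**)$, multiplication by $s_0$ maps $\mathcal O(P)$ into a tensor power of the orbifold cotangent bundle. Thus $K_Y+\Delta$ is big by (CP). Let $(Z,\Delta_Z)$ be the model given by (BCHM), and put $L=K_Z+\Delta_Z$.

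**Lemma 4.1.** *Every prime divisor of $Y$ that is not contracted in $Z$ is visible.*

*Proof.* Suppose $D$ is neither visible nor contracted. Let $p:Y'\to Z$ be a resolution dominating $Y$, and let $D'$ be the strict transform of $D$. The coherent sheaf $p_*\mathcal O(D')$ becomes globally generated after twisting by $rL$, for $r$ large and divisible. By (BCHM), this gives a rational section $\xi$ of $r(K_Y+\Delta)$ with a pole along $D$ and no other pole.

Regard $\xi$ as a rational pluricanonical form and pull it back to $M$. It is holomorphic along divisors that dominate $Y$. Any other divisor of $M$ dominates a visible divisor $D_1$, with multiplicity $m\ge m_{D_1}$. By (2), the pullback has order at least $r(m/m_{D_1}-1)\ge0$ there. So it is an invariant covariant tensor. By $(**)$, $\xi$ has no pole as a section of $r(K_Y+\Delta)$, a contradiction. ∎

**Proposition 4.2.**

(a) *There are no nonzero invariant vector fields or invariant $1$-forms.*

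(b) *The algebra of invariant endomorphisms of $N/V$ is spanned by orthogonal idempotents $e_1,\dots,e_l$.*

*Proof.* At a general point of a divisor of $M$ as in (2), the functions $u_1,\dots,u_b$ are coordinates on a local leaf space of $\mathcal G$. By Lemma 4.1, an invariant tensor of any type is therefore an orbifold tensor on $(Z,\Delta_Z)$. Lemma 2.1 gives (b) and excludes vector fields.

By $(**)$, an invariant $1$-form is an orbifold $1$-form on $(Y,\Delta)$. Such a form is holomorphic on $Y$, hence closed. It vanishes by (H). ∎

## 5. The Killing fields have no zeros

By Proposition 4.2(a), every basic section of $N$ lies in $V$. This applies to $\nabla_{X'}X=\nabla_XX'$ for $X,X'\in\mathfrak a$. So the endomorphism $\nabla X$ preserves $V$.

On $M^\circ$, the second fundamental form of $V$ is therefore an $\mathcal O$-linear map
$$\beta:V\to\operatorname{End}(N/V),\qquad \beta(v)w=\nabla_wv \bmod V .$$
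For $X\in\mathfrak a$, the endomorphism $\beta(X)$ is invariant, so it is a constant linear combination of the $e_j$.

**Lemma 5.1.** *On $M^\circ$ we have $V=\mathfrak a\otimes\mathcal O$. In particular, every basic section of $N$ belongs to $\mathfrak a$.*

*Proof.* Every homomorphism $\ell:V|_{M^\circ}\to\mathcal O$ takes constant values on $\mathfrak a$, by Hartogs' theorem, and is determined by these values. Choose a basis $\ell_1,\dots,\ell_k$ of such homomorphisms and dual elements $X_1,\dots,X_k\in\mathfrak a$.

Let $\mathfrak a_0\subset\mathfrak a$ be the common kernel of the $\ell_i$. Let $V_0\subset N$ be the saturation of the subsheaf generated by $\mathfrak a_0$. On $M^\circ$ we have $V_0=\bigcap\ker\ell_i$ and $V=V_0\oplus\bigoplus\mathcal OX_i$. We show that $V_0=0$.

Let $X\in\mathfrak a_0$. The homomorphisms $v\mapsto\operatorname{tr}(e_j\beta(v))$ vanish on $X$. So $\beta(X)=0$, which means that $\nabla X$ maps $N$ into $V$. Consider the basic $1$-form $\eta_i=\ell_i\circ\nabla X$. For $X'\in\mathfrak a$,
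$$\eta_i(X')=\ell_i(\nabla_XX')=(\ell_i\circ\nabla X'|_V)(X)=0,$$
because $\ell_i\circ\nabla X'|_V$ is a homomorphism $V\to\mathcal O$. So $\eta_i$ is an invariant $1$-form, and it vanishes by Proposition 4.2(a).

Thus $\nabla X$ maps $N$ into $V_0$, and $V_0$ is preserved by $\nabla$. By (1), $R(w,X)=\nabla_w(\nabla X)$ also maps $N$ into $V_0$. Since $b\ge1$, we have $V_0\neq N$. Lemma 3.1 gives $V_0=0$. ∎

**Lemma 5.2.** *A nonzero element of $\mathfrak a$ vanishes nowhere. Hence $M^\circ=M$.*

*Proof.* Fix $x\in M$, and let $I\subset\mathfrak a$ be the subspace of fields vanishing at $x$. If $X\in I$ and $X'\in\mathfrak a$, then $\nabla_{X'}X=\nabla_XX'$ belongs to $I$, by Lemma 5.1. Its covariant derivative at $x$ is $\nabla X'(x)\circ\nabla X(x)$. So the linear space
$$\mathcal A=\{\nabla X(x):X\in I\}\subset\operatorname{End}N_x$$
is closed under composition.

Suppose $\mathcal A$ contains an element that is not nilpotent. Then it contains a nonzero idempotent $A$. By (1), $A\cdot s=0$ at $x$ for every basic covariant tensor $s$. Decompose $s$ according to $N_x=\ker A\oplus\operatorname{im}A$. On the component with $j$ arguments in $\operatorname{im}A$, the derivation $A$ acts by $-j$. So $s(v,\cdot,\dots,\cdot)=0$ for all $v\in\operatorname{im}A$, which contradicts Lemma 3.2.

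Now let $X\in I$. The characteristic polynomial of $\nabla X$ is constant on $M$, so $\nabla X$ is nilpotent everywhere. Proposition 4.2(b) gives $\beta(X)=0$. By Lemma 5.1 and Hartogs' theorem, we can write
$$\nabla X=\sum_i\eta_i\otimes X_i$$
with $X_i\in\mathfrak a$ and linearly independent basic $1$-forms $\eta_i$. By Proposition 4.2(a), the $\eta_i$ remain independent as functionals on $\mathfrak a$. Choose $X_i'\in\mathfrak a$ dual to them. Then $X_i=\nabla_{X_i'}X\in I$. So $\nabla X(x)=0$, and $X=0$ by Lemma 3.3. ∎

## 6. End of the proof of Theorem A

### The leaf space

The foliation $\mathcal G$ is now nonsingular. The general fibres of $\widehat M\to Y$ project to finite unions of compact leaves. Their volumes, for a Hermitian metric on $M$, are uniformly bounded, because fibre integrals of a proper flat map are continuous.

The volume of the leaf through a point is lower semicontinuous in the point. So all leaves have uniformly bounded volume, and in particular they are compact. By Epstein's theorem [Ep], their holonomy groups are finite.

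Thus $B=M/\mathcal G$ is a compact complex orbifold, and $\pi_1(M)\to\pi_1^{\rm orb}(B)$ is surjective. The holomorphic tensors on $B$ are the invariant tensors. By Proposition 4.2,
$$H^0(B,TB)=0,\qquad TB=\bigoplus_j T_j,\qquad \dim\operatorname{Hom}(T_i,T_j)=\delta_{ij}, \tag{3}$$
where $T_j=\operatorname{im}e_j$.

The orbifold $B$ is bimeromorphic to $Z$. By Lemma 4.1, every prime divisor $D$ of $Z$ corresponds to a prime divisor of $B$. The preimage of the latter is the only divisor of $M$ dominating $D$, so by (2) its orbifold multiplicity is $m_D$. Hence $B$ and $(Z,\Delta_Z)$ are isomorphic orbifolds over the complement of a subset of codimension two in $Z$.

We compute degrees on general complete intersection curves in this common open set. By Lemma 2.1, $TB$ and its nonzero direct summands are semistable of the same slope $\mu<0$.

### The bundle $N$ descends

On a local leaf space of $\mathcal F$, choose coordinates $(y,z)\in\mathbb C^b\times\mathfrak a$ in which $\mathfrak a$ acts by translations in $z$. The coefficients of $\nabla$ and of all basic tensors are independent of $z$.

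Continue these coordinates along a loop with trivial holonomy in a leaf of $\mathcal G$. They return as $(y,z+\psi(y))$, and this change of coordinates preserves the coefficients of all basic tensors. Its differential is $1+A$, with $A=d\psi$ and $A^2=0$. So $\exp(kA)$ fixes every basic tensor $\tau$ for all integers $k$, and hence $A\cdot\tau=0$. Lemmas 3.3 and 5.2 give $A=0$.

The frame $\partial_y,\partial_z$ is therefore single-valued near the holonomy cover of each leaf. So $N$ descends to a bundle $E$ on $B$, with an exact sequence
$$0\to\mathfrak a\otimes\mathcal O_B\to E\xrightarrow{\ \rho\ }TB\to0 . \tag{4}$$
The connection descends to an operator $\nabla:E\to E^*\otimes E$ satisfying $\nabla(hs)=\rho^*dh\otimes s+h\nabla s$.

Let $\operatorname{at}(E)\in H^1(\Omega^1_B\otimes\operatorname{End}E)$ be the Atiyah class [At]. The existence of this operator says that its image in $H^1(E^*\otimes\operatorname{End}E)$ is zero. The long exact sequence of the dual of (4), tensored with $\operatorname{End}E$, then gives
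$$\operatorname{at}(E)\in H^1(\Omega_B^1)\cdot H^0(\operatorname{End}E). \tag{5}$$

**Lemma 6.1.** *There is a direct summand $T'$ of $TB$, of rank $r\ge1$, such that $2(r+1)\operatorname{ch}_2(T')=c_1(T')^2$ in $H^2(B,\Omega^2_B)$.*

*Proof.* By (3), $H^0(E)=\mathfrak a$. So every direct sum decomposition of $E$ decomposes the sequence (4). Choose an indecomposable summand $E'$ with
$$0\to\mathcal O^h\to E'\to T'\to0,\qquad r=\operatorname{rk}T'\ge1 .$$
The algebra $H^0(\operatorname{End}E')$ is local. By (5),
$$\operatorname{at}(E')=\gamma\otimes1+\sum_i\gamma_i\otimes n_i,$$
where $\gamma,\gamma_i\in H^1(\Omega_B^1)$ and the $n_i$ lie in its nilpotent radical. Taking traces of powers gives, with the usual normalization,
$$c_1(T')=(r+h)\gamma,\qquad \operatorname{ch}_2(T')=\tfrac12(r+h)\gamma^2 . \tag{6}$$
In particular $\gamma\ne0$, because $T'$ has negative degree.

We claim that $h\le1$. Choose $j$ such that the component $\gamma^j$ of $\gamma$ in $H^1(T_j^*)$ is nonzero. The Atiyah class annihilates global sections, since they lift to the jet bundle. So the linear map
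$$\mathbb C^h\to H^1(T_j^*)\otimes\mathbb C^h,\qquad X\mapsto\gamma^j\otimes X+\sum_i\gamma_i^j\otimes n_iX$$
takes values in the kernel of $H^1(T_j^*\otimes\mathcal O^h)\to H^1(T_j^*\otimes E')$. This kernel is a quotient of $\operatorname{Hom}(T_j,T')$, so it has dimension at most one by (3). The map is also injective: contracting with a functional equal to $1$ on $\gamma^j$ gives the identity plus a nilpotent map. This proves the claim.

If $h=1$, the lemma follows from (6).

If $h=0$, then $T'$ is indecomposable. So $T'=T_j$ for some $j$, and $\operatorname{at}(T_j)=\gamma\otimes1$. The Atiyah class of $TB$ is symmetric in its two covariant arguments, since it can be computed with torsion-free connections. Its $T_j$-component therefore satisfies $\gamma(u)e_jv=\gamma(v)e_ju$ in $H^1(\Omega^1_B\otimes\Omega^1_B\otimes TB)$. Taking the trace in $v$ gives $r\gamma=e_j^*\gamma$. As $e_j^*$ is idempotent, $r=1$ and $\gamma\in H^1(T_j^*)$. Then $\gamma^2=0$, because $\Lambda^2T_j^*=0$. Both sides of the required identity vanish. ∎

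### The representation

By Hironaka's Chow lemma [Hi] and functorial principalization, a sequence of blow-ups with smooth centres gives an orbifold $\sigma:B'\to B$ with projective underlying space and a morphism $p:B'\to Z$. Such blow-ups do not change the orbifold fundamental group. Let $\omega_0$ be a Kähler form on $B'$, and let $\chi\ge0$ represent $p^*L$.

Let $e:TB\to T'$ be the projection. Following Simpson's construction [Si], put
$$H=\mathcal O\oplus\sigma^*T',\qquad \theta_v(a,w)=\big(0,\ a\,e(d\sigma(v))\big)\quad(v\in TB').$$
Then $\theta\wedge\theta=0$, so $(H,\theta)$ is a Higgs bundle.

A $\theta$-invariant subsheaf not contained in $\sigma^*T'$ has full rank. Hence every nonzero invariant subsheaf $S$ of smaller rank satisfies
$$\mu_\chi(S)\le\mu<\frac{r\mu}{r+1}=\mu_\chi(H).$$
By the Chern–Weil formula, the numbers $c_1(S)\cdot\chi^{b-1-i}\omega_0^i$ are bounded above independently of $S\subset H$. So $(H,\theta)$ is stable for the Kähler form $\chi+\varepsilon\omega_0$ when $\varepsilon>0$ is small.

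By Lemma 6.1 and (S), the Hitchin–Simpson connection on $\operatorname{End}H$ is flat, and the induced metric is harmonic. By (H), its monodromy is finite. On a finite orbifold cover of $B'$, the harmonic metric is then a harmonic map from a compact orbifold to a symmetric space of nonpositive curvature, so it is constant. This means that $\operatorname{ad}\theta=0$. But $\theta$ is nonzero and nilpotent. This contradiction proves Theorem A. ∎

## 7. Proof of Theorem B

A geometric structure *of affine type* is a holomorphic map from the bundle of $k$-frames to an affine variety, equivariant for an algebraic action of the jet group. It is *rigid* if its local automorphisms are determined by their jets of some fixed order. We also verify Gromov's infinitesimal form of this condition.

### A criterion for rigidity

Let $\operatorname{Conn}(M)\to M$ be the affine bundle whose sections are the torsion-free connections. It is modelled on $S^2T^*M\otimes TM$. Say that $M$ has *property* (I) if there is a holomorphic map $\varphi$ from $\operatorname{Conn}(M)$ to a direct sum of tensor bundles that is affine and injective on each fibre.

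Such a $\varphi$ is a section of a vector bundle associated with an algebraic representation of the group of $2$-jets. So it is a geometric structure of affine type.

It is also rigid. In local coordinates $u$, let $h=\mathrm{id}+P+\cdots$, with $P$ homogeneous of degree $k+1\ge2$. Suppose $h$ preserves the $(k-1)$-jet of $\varphi$ at $0$. If $\Gamma_0$ is the flat coordinate connection, then
$$h^*\Gamma_0=\Gamma_0+\operatorname{Hess}P+O(|u|^k),\qquad h^*(\varphi(\Gamma_0))=\varphi(\Gamma_0)+O(|u|^k).$$
So the linear part of $\varphi$ at $0$ annihilates $\operatorname{Hess}P$, and $P=0$. Thus local automorphisms and isometric jets are determined by their $1$-jets.

Property (I) passes to products. Indeed, a torsion-free connection at a point of $M_1\times M_2$ is uniquely the sum of a product connection and a tensor with only mixed components. So it suffices to treat the dimensions $n=5+d$ with $0\le d\le4$.

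### The manifold

We start with a family of tori of the kind studied by Blanchard and Sommese [So]. The sections of $\Omega^1_{\mathbb P^3}(2)$ are the alternating forms on $\mathbb C^4$, and a nondegenerate form gives a section without zeros. Choose a basis $X_1,\dots,X_6$ that is orthonormal for the Pfaffian quadratic form. Every nonzero real combination has nonzero Pfaffian. So the $X_j$ span a lattice in every fibre of $\Omega^1_{\mathbb P^3}(2)$.

Put $Q=\Omega^1_{\mathbb P^3}(2)\oplus\mathcal O^d$ and $g=3+d$. Adding the sections $1$ and $i$ of each trivial summand, we get sections $X_1,\dots,X_{2g}$ spanning a lattice in every fibre of $Q$. Let $J\to\mathbb P^3$ be the resulting family of tori.

Let $S\subset\mathbb P^3$ be the Fermat sextic surface. It is simply connected, $K_S=\mathcal O_S(2)$, and its Picard number is $86$ [Be]. Since $\operatorname{Pic}S$ is primitive in $H^2(S,\mathbb Z)$ and $2g\le14$, we can choose line bundles $L_1,\dots,L_{2g}$ whose classes are part of a basis of $H^2(S,\mathbb Z)$.

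Let $g^j_{\alpha\beta}$ be their transition functions on a cover $(U_\alpha)$ of $S$. Glue the families $J|_{U_\alpha}$ by the translations
$$\frac1{2\pi i}\sum_j(\log g^j_{\alpha\beta})\,X_j .$$
These are well defined and form a cocycle modulo the lattice. We obtain a compact complex manifold $\pi:M\to S$ of dimension $5+d$.

Its vertical tangent bundle is $\pi^*Q$, and $\det Q|_S=\mathcal O_S(2)=K_S$. So $K_M$ is trivial. As a smooth manifold, $M$ is the principal $(S^1)^{2g}$-bundle with Chern classes $c_1(L_j)$. The boundary map $\pi_2(S)=H_2(S,\mathbb Z)\to\mathbb Z^{2g}$ is surjective by our choice of the $L_j$. So $M$ is simply connected.

### Property (I) near one fibre

Fix $s\in S$. Choose affine coordinates $x\in\mathbb C^3$ on $\mathbb P^3$ centred at $s$, with $T_sS=\{dx_3=0\}$. In the frame $dx_1,dx_2,dx_3$, the global sections of $\Omega^1_{\mathbb P^3}(2)$ are the maps $x\mapsto ax+c$ with $a$ skew-symmetric. So $W=J|_{\mathbb C^3}$ is the quotient of $\mathbb C^3\times\mathbb C^3\times\mathbb C^d$ by a group of affine maps
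$$(x,z,t)\mapsto(x,\ z+ax+c,\ t+c'),\qquad a^{\mathsf T}=-a .$$
Thus $W$ has a flat torsion-free connection $\nabla^W$. It also carries the forms $dt_j$, the symmetric form $G=\sum dx_i\,dz_i$, and the $3$-form
$$\Psi=dz_1\wedge dx_2\wedge dx_3+dx_1\wedge dz_2\wedge dx_3+dx_1\wedge dx_2\wedge dz_3 .$$
Here $G$ descends because $a$ is skew, and $\Psi$ descends because $\operatorname{tr}a=0$.

For a small neighbourhood $U$ of $s$ in $S$, identify $\pi^{-1}(U)$ with the hypersurface $J|_U\subset W$. Along it, define
$$\kappa:TW\to T^*M\oplus\Lambda^2T^*M\oplus\mathcal O^d,\qquad \kappa(w)=\big(G(w,\cdot),\ \Psi(w,\cdot,\cdot),\ dt(w)\big).$$
On $\pi^{-1}(s)$, the bundle $TM$ is spanned by $\partial_{x_1},\partial_{x_2}$, the $\partial_{z_i}$ and the $\partial_{t_j}$. If the first and third components of $\kappa(w)$ vanish, then $w$ is a multiple of $\partial_{z_3}$. Since $\Psi(\partial_{z_3},\partial_{x_1},\partial_{x_2})=1$, the map $\kappa$ is injective along $\pi^{-1}(s)$.

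For $\Gamma\in\operatorname{Conn}(M)$, the difference $\nabla^W-\Gamma$ lies in $S^2T^*M\otimes TW$. So $\Gamma\mapsto\kappa(\nabla^W-\Gamma)$ is an affine map, defined over $\pi^{-1}(U)$, from $\operatorname{Conn}(M)$ to
$$\mathcal B=S^2T^*M\otimes(T^*M\oplus\Lambda^2T^*M\oplus\mathcal O^d).$$
It is injective at every point of $\pi^{-1}(s)$.

### Globalization

Let $\mathcal C$ be the vector bundle of affine maps $\operatorname{Conn}(M)\to\mathcal B$. By Grauert's theorem, $\pi_*\mathcal C$ is coherent. As $K_S$ is ample, for large $k$ the sheaf $\pi_*\mathcal C\otimes K_S^k$ is generated by global sections $\varphi_1,\dots,\varphi_m$.

Near each fibre, the local map constructed above is a combination of the $\varphi_i$. So
$$(\varphi_1,\dots,\varphi_m):\operatorname{Conn}(M)\to(\mathcal B\otimes\pi^*K_S^k)^{\oplus m}$$
is injective at every point of $M$. Finally, $\pi^*K_S\cong\det(\pi^*Q)$ is a line subbundle of $TM^{\otimes g}$. So the target embeds in a direct sum of tensor bundles, and $M$ has property (I). ∎

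## 8. Proof of Theorem C

The example is a complex pp-wave whose profile contains a theta function. Let
$$\vartheta(z)=\sum_{k\in\mathbb Z}e^{-\pi k^2+2\pi ikz},\qquad f(z,w)=e^{2\pi iw}\vartheta(z).$$
Recall that $\vartheta(z+1)=\vartheta(z)$ and $\vartheta(z+i)=e^{\pi-2\pi iz}\vartheta(z)$. On $\mathbb C^5$, consider the holomorphic Riemannian metric
$$g=2\,dz\,dv+dw^2+2\,dx\,dy+f(z,w)\,dy^2 .$$

**A compact quotient.** Put $\lambda=(3+\sqrt5)/2$ and $\Lambda=\mathbb Z+\mathbb Z\frac{\log\lambda}{\pi i}$. On the space $\mathbb C^3$ with coordinates $(z,w,v)$, consider the translation group $T=\mathbb Z\times\Lambda\times\frac12\Lambda$ and the map
$$\gamma_0(z,w,v)=\big(z+i,\ w+z+\tfrac i2,\ v-w-\tfrac z2\big).$$
The linear part of $\gamma_0$ is unipotent and preserves $T$. The group $T$ is a lattice in the real hyperplane $\operatorname{Im}z=0$, and $\gamma_0$ increases $\operatorname{Im}z$ by one. So $\Gamma_0=T\rtimes\langle\gamma_0\rangle$ acts freely, properly and cocompactly on $\mathbb C^3$.

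Direct substitution shows that $\Gamma_0$ preserves $2\,dz\,dv+dw^2$ and that $\gamma_0^*f=f$. The elements of $T$ multiply $f$ by powers of $\lambda^2$. Hence $\gamma^*f=\lambda^{2k(\gamma)}f$ for a homomorphism $k:\Gamma_0\to\mathbb Z$. Let $\gamma$ act on the remaining coordinates by
$$(x,y)\mapsto(\lambda^{k(\gamma)}x,\ \lambda^{-k(\gamma)}y).$$
Then $\Gamma_0$ preserves $g$.

The matrix $\operatorname{diag}(\lambda,\lambda^{-1})$ preserves a lattice $\Lambda'\subset\mathbb C^2$, namely $\mathbb Z[i]^2$ written in an eigenbasis of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The group $\Lambda'\rtimes\Gamma_0$ acts freely, properly, cocompactly and isometrically on $\mathbb C^5$. So $g$ descends to a compact complex fivefold.

**A nonconstant local invariant.** Let $h=2\,dz\,dv+dw^2$, and let $a,c$ range over $z,w,v$. The nonzero Christoffel symbols of $g$ are among
$$\Gamma^a_{yy}=-\tfrac12h^{ac}\partial_cf,\qquad \Gamma^x_{ay}=\Gamma^x_{ya}=\tfrac12\partial_af .$$
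Hence
$$\nabla dy=\nabla dz=0,\qquad \nabla dw=\pi if\,dy^2,\qquad \operatorname{Ric}=-\tfrac12(\partial_w^2f)\,dy^2=2\pi^2f\,dy^2 .$$
The Ricci tensor vanishes exactly where $\vartheta(z)=0$. This already shows that $g$ is not locally homogeneous.

Away from this divisor, $\nabla\operatorname{Ric}=\alpha\otimes\operatorname{Ric}$ with $\alpha=df/f$. Put $P=(\log\vartheta)''$, a nonconstant elliptic function. Then
$$S:=\nabla\alpha+\operatorname{Ric}=P(z)\,dz^2,\qquad(\nabla S)^{\otimes2}=\frac{P'^2}{P^3}\,S^{\otimes3}.$$
So every local isometry preserves the meromorphic function $P'^2/P^3$. This function has a pole at each zero of $P$, so it is not constant on any open set. Therefore $g$ is not locally homogeneous on any open set.

For $n>5$, take the product with a flat complex torus. The same formulas apply. ∎
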